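\documentclass[12pt, a4paper]{amsart}
\usepackage{hyperref, fullpage, amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}

\begin{document}

\title{Rational points over algebraic fields with small absolute Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
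Assume that Tate--Shafarevich groups over number fields are finite.
We prove that all smooth varieties satisfy the Hasse principle over every algebraic extension of $\Q$
whose absolute Galois group is a finitely generated pro-$p$ group.
We deduce that the fixed field of any automorphism of $\Qbar$ is henselian, is real closed,
or has no nontrivial torsors under abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Fehm and Jahnke \cite{FehmJahnke} compare two finiteness conditions on a field $K$ of characteristic zero,
and show that the first is strictly stronger than the second:
\begin{enumerate}
\item[$\mathrm{(F1)}$] $K$ has finitely many extensions of each degree, i.e.~its absolute Galois group $G_K$ is small.
\item[$\mathrm{(F2)}$] $L^\times/(L^\times)^n$ is finite for all finite extensions $L/K$ and all $n\geq1$.
\end{enumerate}
Much of the interest in these conditions comes from the expectation that a field with few extensions has many rational points.
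Supersimple fields satisfy $\mathrm{(F1)}$ \cite{PP} and, if infinite, are conjectured to be pseudo-algebraically closed (PAC).
Koenigsmann conjectured that $\mathrm{(F1)}$ alone makes an infinite field {\em large},
meaning that a smooth variety with a rational point has a Zariski dense set of them, see \cite{JK,CFTY}.

These questions are open already for subfields of $\Qbar$.
By a theorem of Jarden, the fixed field of $(\sigma_1,\dots,\sigma_e)\in G_\Q^e$ is PAC for {\em almost all} tuples \cite[18.6.1]{FJ}.
For {\em all} tuples one can at best hope for a local-global principle.
One is known for fields of totally split numbers, whose Galois groups are generated by decomposition groups \cite{MB}.
If $G_K$ is a finitely generated pro-$p$ group, then its structure is known \cite{Efrat} and $K$ is large \cite{CT,Jarden},
but largeness does not provide a first point on a variety.
The same limitation applies to the theorem of Im and Larsen \cite{IL} that nonzero abelian varieties have infinite rank when $G_K$ is procyclic.
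Over supersimple fields, points have been found on special varieties such as conics and generic hyperelliptic curves \cite{PSW,MPP}.
We know of no published result, even a conditional one, that covers all varieties when $G_K\cong\Z_p$.

We prove the local-global principle for all varieties in the pro-$p$ case.
The three theorems below are {\em conditional} on the following standard conjecture:
\begin{enumerate}
\item[$\mathrm{(TS)}$] The Tate--Shafarevich group of an abelian variety over a number field is finite.
\end{enumerate}
Varieties are geometrically integral, and ``simply connected'' refers to the algebraic closure.
A {\em place} $v$ of $K\subseteq\Qbar$ is an equivalence class of nontrivial absolute values.
We write $K^v$ for the algebraic part of the completion at $v$,
so $K^v$ is a henselization of $K$, a real closure of $K$, or $\Qbar$.

\begin{Theorem}\label{thm:main}
Assume $\mathrm{(TS)}$. Let $K\subseteq\Qbar$ be a field such that $G_K$ is a finitely generated pro-$p$ group.
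If $X$ is a smooth $K$-variety with $X(K^v)\neq\emptyset$ for all places $v$, then $X(K)\neq\emptyset$.
In particular, $K$ is PAC if $K^v=\Qbar$ for all $v$.
\end{Theorem}

This gives an analogue of Lang's theorem on finite fields for every element of $G_\Q$:

\begin{Theorem}\label{thm:cyclic}
Assume $\mathrm{(TS)}$. Let $K$ be the fixed field of some $\sigma\in G_\Q$, and suppose that $K$ is neither henselian nor real closed.
Then every $K$-variety has a zero-cycle of degree one, and $H^1(K,A)=0$ for every abelian variety $A$ over $K$.
If $G_K\cong\Z_p$, then $K$ is PAC.
\end{Theorem}

Both results are deduced from one that needs only the weaker of the two conditions:

\begin{Theorem}\label{thm:F2}
Assume $\mathrm{(TS)}$. Let $K\subseteq\Qbar$ satisfy $\mathrm{(F2)}$, and let $Y$ be a smooth projective simply connected $K$-variety
with $Y(K^v)\neq\emptyset$ for all places $v$. Then $Y$ has a zero-cycle of degree one.
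\end{Theorem}

\noindent
Under $\mathrm{(TS)}$, the conjecture on supersimple fields follows for subfields of $\Qbar$ with pro-$p$ absolute Galois group
(Corollary \ref{cor:simple}). We do not settle it, or Koenigsmann's conjecture, in general.

The usual way to get a point on a torsor from $\mathrm{(TS)}$ is to twist until the torsor generates a Selmer group.
This method is due to Swinnerton-Dyer, see \cite{HS}, and Schoen \cite{Schoen} and \c{C}iperiani--Wiles \cite{CW} use related ideas.
It requires an odd Selmer rank, which a given abelian variety need not offer.
We therefore first replace the torsor by a simply connected variety (Section \ref{sec:reduction}).
This step is unconditional; it uses a finite quotient of a product of torsors, in the spirit of \cite{IL}.
On the new variety we find a curve whose Jacobian has large monodromy and odd rank over a quadratic extension (Section \ref{sec:curves}).
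We then use the twists of Mazur and Rubin \cite{MR}.
Here $\mathrm{(F2)}$ allows us to choose the twist so that it becomes trivial over $K$ (Section \ref{sec:twists}).

\section{Reduction to simply connected varieties}
\label{sec:reduction}

\noindent
In this section $K$ is any field of characteristic zero. Let $C_p$ be the cyclic group of order $p$.

\begin{Fact}[\cite{CT,Jarden}]\label{fact:large}
If $G_K$ is pro-$p$, then $K$ is large, and a $K$-variety with a zero-cycle of degree prime to $p$ has a $K$-point.
\end{Fact}

\begin{Proposition}\label{prop:Y}
Suppose that $G_K$ is a finitely generated pro-$p$ group.
Let $T$ be a torsor under an abelian variety $A$ whose class in $H^1(K,A)$ has order $p$.
Then there is a smooth projective simply connected $K$-variety $Y$ with $Y(K)=\emptyset$,
such that $Y(L)\neq\emptyset$ for every algebraic extension $L/K$ with $T(L)\neq\emptyset$.
\end{Proposition}

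\begin{proof}
Since $p[T]=0$, there is a morphism $s:T^p\to A$ with
$$s(x_1+a_1,\dots,x_p+a_p)=s(x_1,\dots,x_p)+a_1+\dots+a_p.$$
It is symmetric, so $C_p$ acts on $X=s^{-1}(0)\cong T^{p-1}$ by permuting the coordinates cyclically.
Let $H=C_p^r$, where $r$ exceeds the number of generators of $G_K$, and let $I$ be the set of epimorphisms $\chi:H\to C_p$.
Let $H$ act on $X^I$, on the factor with index $\chi$ through $\chi$.
The action is faithful, hence free on a dense open subset $U$.
Let $Y\to X^I/H$ be a projective resolution of singularities that is an isomorphism over $U/H$.

If $T(L)\neq\emptyset$, then $U(L)\neq\emptyset$ by Fact \ref{fact:large}, so $Y(L)\neq\emptyset$.
Suppose that $Y(K)\neq\emptyset$. By the same fact $U/H$ has a $K$-point.
So there are $x\in U(\overline K)$ and a continuous homomorphism $\psi:G_K\to H$ with $g(x)=\psi(g)x$ for all $g\in G_K$.
By the choice of $r$, $\psi$ is not onto, so $\chi\circ\psi$ is trivial for some $\chi\in I$.
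The corresponding coordinate of $x$ lies in $X(K)$. This contradicts $T(K)=\emptyset$.

To see that $Y$ is simply connected we may work over $\mathbb{C}$.
Take a point $(x,\dots,x)$ of $X$ as origin.
Then $X(\mathbb{C})=W/\Lambda$, where $W$ is the kernel of the sum map $\mathrm{Lie}(A)^p\to\mathrm{Lie}(A)$,
and a generator of $C_p$ acts linearly on $W$ without the eigenvalue $1$.
Thus $X^I/H=W^I/\Pi$ with $\Pi=\Lambda^I\rtimes H$.
If $\chi(h)\neq1$ and $\lambda$ lies in the factor of $\Lambda^I$ with index $\chi$, then $(\lambda,h)$ has a fixed point in $W^I$.
These elements generate $\Pi$, so $W^I/\Pi$ is simply connected \cite{Armstrong}.
Resolving quotient singularities does not change the fundamental group \cite[Thm.~7.8]{Kollar}.
\end{proof}

\begin{Corollary}
Suppose that $G_K$ is a finitely generated pro-$p$ group.
If every smooth projective simply connected $K$-variety has a $K$-point, then $K$ is PAC.
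\end{Corollary}

\begin{proof}
The groups $H^1(K,A)$ are $p$-primary, so they vanish by Proposition \ref{prop:Y}.
Also $\mathrm{Br}(K)=0$, as Severi--Brauer varieties are simply connected.
Hence every smooth projective curve has a divisor of degree one, and so infinitely many $K$-points by Fact \ref{fact:large}.
\end{proof}

\section{Constructing curves}
\label{sec:curves}

\noindent
From now on $F$ denotes a number field and $F_v$ its completion at $v$.
An $F$-variety is {\em locally soluble} if it has a point over every $F_v$.

\begin{Lemma}\label{lem:descend}
Let $K\subseteq\Qbar$, and let $X$ be a smooth $K$-variety with $X(K^v)\neq\emptyset$ for all $v$.
Then $X$ has a locally soluble model over every sufficiently large number field $F\subseteq K$.
\end{Lemma}

\begin{proof}
Fix a model over some number field in $K$.
For each larger $F\subseteq K$, the set of places $v$ with $X(F_v)=\emptyset$ is finite, by Lang--Weil and Hensel's lemma.
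These sets form an inverse system. A point of its limit would be a place $v$ of $K$ with $X(K^v)=\emptyset$.
So one of the sets is empty, and then so are all later ones.
\end{proof}

The next lemma is the simplest case of the fibration method.

\begin{Lemma}\label{lem:pencil}
Let $X$ be a smooth projective locally soluble $F$-variety of dimension at least two,
and $(X_x)_{x\in\mathbb{P}^1}$ a Lefschetz pencil with geometrically integral members.
Then there are a finite set $\Sigma$ of places and nonempty open sets $\Omega_v\subseteq\mathbb{P}^1(F_v)$, $v\in\Sigma$,
such that $X_x$ is locally soluble whenever $x\in\mathbb{P}^1(F)$ lies in all $\Omega_v$.
\end{Lemma}

\begin{proof}
Away from a finite set $\Sigma$, the pencil extends to a flat projective family with geometrically integral fibres.
After enlarging $\Sigma$, each fibre over a finite field has a smooth rational point by Lang--Weil, and such points lift.
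For $v\in\Sigma$, the set $X(F_v)$ is Zariski dense, so it contains a point at which the map to $\mathbb{P}^1$ is defined and smooth.
The implicit function theorem gives $\Omega_v$.
\end{proof}

We use the Picard--Lefschetz theory of \cite[Ch.~2--3]{Voisin}.
The members of a Lefschetz pencil are geometrically integral if $\dim X\geq3$.
This also holds on a surface, provided the genus of the members exceeds the irregularity:
then the vanishing cycles, being conjugate up to sign, are all nonzero in homology, so no node disconnects its curve.
By Lemma \ref{lem:pencil} and weak approximation we may therefore cut $X$ down to a locally soluble smooth surface
using any very ample classes, and further to a curve using any sufficiently positive class.

\begin{Proposition}\label{prop:curve}
Let $F$ contain $\mu_p$. Let $Y$ be a smooth projective simply connected and locally soluble $F$-variety of dimension $n\geq2$,
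let $Q$ be a closed point of $Y$, and let $S_0$ be a finite set of places.
Then there is a smooth projective $F$-curve $C$ of genus at least $5$ with a morphism $C\to Y$ such that, with $J$ its Jacobian and $V=J[p]$:
\begin{enumerate}
\item $C$ is locally soluble and has a divisor of degree $\deg Q$.
\item The canonical bundle of $C$ is a square in $\Pic(C)$. Let $q$ be the quadratic form on $J[2]$ given by a square root.
\item The image $\Gamma$ of $G_F$ in $\mathrm{GL}(V)$ is $\mathrm{Sp}(V)$ if $p$ is odd, and $\mathrm{O}(V,q)$ if $p=2$.
\item At some finite place $v_0\notin S_0$ with $v_0\nmid2p$, the curve $C$ has a regular model
whose geometric special fibre is integral, with one node and no other singularity.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $Y'$ be the blow-up of $Y$ at $Q$, with exceptional divisor $R$.
Choose very ample classes $D_i=A_i-R$ for $1\leq i\leq n-1$, with $A_i\in\Pic(Y)$.
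Cut $Y'$ by members of $D_1,\dots,D_{n-2}$ to get a locally soluble smooth surface $Z$.
It is simply connected by the Lefschetz theorem.
We take $A_{n-1}$ so that $K_Y+\sum_iA_i=2M$, where $M$ is a large multiple of an ample class.
Let $(C_x)$ be a Lefschetz pencil on $Z$ in the class $D_{n-1}$.
Its smooth members have large genus and satisfy $C_x\cdot R=\deg Q$.
Since $K_{Y'}=K_Y+(n-1)R$, their canonical class is $2M|_{C_x}$.

The geometric monodromy group $\Gamma_0$ on $V=H_1(C_x,\F_p)$ is generated by the transvections
$y\mapsto y+\langle y,\delta\rangle\delta$ along the vanishing cycles $\delta$.
These cycles are conjugate up to sign, and they span $V$ because $H_1(Z,\F_p)=0$.
A nonzero invariant subspace is not orthogonal to all of them, so it contains one, and hence all of them.
Thus $\Gamma_0$ is irreducible.
By McLaughlin's classification of irreducible groups generated by transvections \cite{McL1,McL2}, $\Gamma_0=\mathrm{Sp}(V)$ if $p$ is odd.
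If $p=2$, then $\Gamma_0$ preserves $q$, so it is either $\mathrm{O}(V,q)$ or a symmetric group whose transvections are the transpositions.
For $M$ large, the linear system contains a curve with an $E_6$ singularity and unfolds this singularity versally.
Hence $\Gamma_0$ contains three distinct commuting transvections and a fourth one that commutes with none of them.
This is impossible for transpositions, so $\Gamma_0=\mathrm{O}(V,q)$.
The arithmetic monodromy preserves the Weil pairing and $q$, so it also equals $\Gamma_0$.
Thus (3) holds for all $x$ in a Hilbert subset of $F$.

Choose $v_0\notin S_0\cup\Sigma$ with $v_0\nmid2p$ at which the pencil reduces to a Lefschetz pencil with geometrically integral members,
and such that some singular member has its parameter $x_0$ in the valuation ring of $F_{v_0}$.
Then (4) holds whenever $v_0(x-x_0)=1$.
Hilbert sets satisfy weak approximation \cite{Ekedahl},
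so we can impose this condition and those of Lemma \ref{lem:pencil} together with (3).
\end{proof}

We record some properties of $\Gamma$. It acts absolutely irreducibly on $V$.
We have $H^1(\Gamma,V)=0$; for odd $p$ because $-1\in\Gamma$, and for $p=2$ by \cite{JP}.
The group $\mathrm{Sp}(V)$ is perfect.
The abelianization of $\mathrm{O}(J[2],q)$ has order two and is given by the Dickson invariant
$$\Delta(\gamma)=\dim J[2]^\gamma\bmod2.$$
Finally, some $\gamma\in\Gamma$ has $\dim V^\gamma=1$: take a product of transvections along $\dim V-1$ independent vanishing cycles.

By (4), the N\'eron model of $J$ at $v_0$ has connected special fibre, and inertia acts on $J[2]$ through a nontrivial transvection.
So $\Delta$, viewed as a character of $G_F$, is ramified at $v_0$.

\section{Constructing twists}
\label{sec:twists}

\noindent
In this section we assume $\mathrm{(TS)}$ and keep the notation of Proposition \ref{prop:curve}.
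Let $S$ consist of the archimedean places of $F$, those dividing $2p$, and those of bad reduction for $J$. Put $S'=S\setminus\{v_0\}$.
We fix $d\in F^\times$ such that
\begin{equation}\label{eq:d}
 E=F(\sqrt d)\mbox{ is split at all places in $S'$ and inert at $v_0$},
\end{equation}
and write $c$ for the generator of $\mathrm{Gal}(E/F)$.
The description of the abelianization of $\Gamma$ shows that $G_E$ still maps onto $\Gamma$. In particular $J(E)[p]=0$.
Our goal is the following result.

\begin{Proposition}\label{prop:kill}
Let $E\subseteq K\subseteq\Qbar$ with $K^\times/(K^\times)^p$ finite.
Then every element of $\Sha(J/F)[p]$ vanishes in $H^1(K,J)$.
\end{Proposition}

Let $\ell\in\{2,p\}$, $k\in\{F,E\}$ and $u\in k^\times$. Let $\chi_u:G_k\to\Z/\ell$ be the Kummer character of $u$,
and $\zeta$ a primitive $\ell$-th root of unity.
We denote by $J_u$ the twist of $J\otimes\Z[\zeta]$ by $\zeta^{\chi_u}$, cf.~\cite{MR}. For $\ell=2$ this is the quadratic twist.
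If $k'=k(u^{1/\ell})\neq k$, then $J_u$ is the kernel of the norm $\mathrm{Res}_{k'/k}J\to J$,
and $J_u[1-\zeta]$ is the diagonal copy of $J[\ell]$.
For a place $v$ of $k$, let $L_v(u)\subseteq H^1(k_v,J[\ell])$ be the image of $J_u(k_v)$ under the Kummer map for $1-\zeta$.
If $u$ is an $\ell$-th power in $k_v$, this is the usual Kummer image of $J(k_v)$.

\begin{Lemma}\label{lem:local}
Let $v$ be a place of $k$ not above $S'$.
\begin{enumerate}
\item If $\ell\mid v(u)$, then $L_v(u)$ is the unramified subgroup $H^1_\ur$.
\item If $\ell\nmid v(u)$ and $v\nmid v_0$, then $L_v(u)\cap H^1_\ur=0$ and $\dim L_v(u)=\dim J(k_v)[\ell]$.
If this dimension is one, then $L_v(u)$ is the same for all such $u$, and it is isotropic for the local Tate pairing.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $v\nmid\ell$, both $L_v(u)$ and $H^1_\ur$ have the same order as $J(k_v)[\ell]$.
In case (1), $J_u\cong J^{\ell-1}$ over the maximal unramified extension of $k_v$.
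Its points over that field form an $\ell$-divisible group, since the special fibre of the N\'eron model is connected.
So $L_v(u)\subseteq H^1_\ur$.

In case (2), the Kummer class of a point $\tau\in J(k_v)[\ell]\subseteq J_u(k_v)$ is $\pm\chi_u\cup\tau+\delta(\tau)$.
Here $\delta$ is the Kummer map of $J$ if $\ell=2$.
For odd $\ell$ we have $\delta=0$, because $J_u[(1-\zeta)^2]$ is the twist of $J[\ell]\otimes\Z[\zeta]/(1-\zeta)^2$.
These classes are ramified for $\tau\neq0$, so they exhaust $L_v(u)$.
Suppose that $\tau$ spans $J(k_v)[\ell]$. Then $\tau\in\tau^\perp=(\mathrm{Frob}_v-1)J[\ell]$, so $\eta\cup\tau=0$ for every unramified character $\eta$.
Hence $L_v(u)$ is independent of $u$.
It is isotropic by Tate duality for $J_u$ if $\ell=2$, and because $\langle\tau,\tau\rangle=0$ if $\ell$ is odd.
\end{proof}

For $\ell=2$ we will use the following parity formula for the $2$-Selmer groups of quadratic twists
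of a principally polarized abelian variety \cite[\S5]{Morgan}:
\begin{equation}\label{eq:parity}
 \dim\Sel_2(J_u)-\dim\Sel_2(J_{u'})\equiv\sum_v\dim L_v(u)/(L_v(u)\cap L_v(u'))\pmod2.
\end{equation}
By Proposition \ref{prop:curve}(2), the principal polarization of $J$ and of each of its quadratic twists comes from a rational symmetric theta divisor.
So the Cassels--Tate pairing is alternating \cite{PS}. By $\mathrm{(TS)}$ it is perfect,
and the $\ell$-torsion of each of these Tate--Shafarevich groups has even dimension.

\begin{Lemma}\label{lem:odd}
The dimension of $\Sel_p(J/E)$ is odd.
\end{Lemma}

\begin{proof}
Take $\ell=2$ and $k=F$. The groups $L_v(d)$ and $L_v(1)$ agree unless $v\notin S$ and $v(d)$ is odd.
So \eqref{eq:parity} and Lemma \ref{lem:local} give
$$
 \mathrm{rk}\,J(E)=\mathrm{rk}\,J(F)+\mathrm{rk}\,J_d(F)\equiv\sum_{v\notin S,\ v(d)\ \mathrm{odd}}\Delta(\mathrm{Frob}_v)\pmod 2.
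$$
The right hand side is the sum over all $v\notin S$ of the local invariants of $\Delta\cup\chi_d$, taken in $\Z/2$.
The invariants at $S'$ vanish. The one at $v_0$ does not, since there $\Delta$ is ramified while $\chi_d$ is unramified and nontrivial.
By reciprocity $\mathrm{rk}\,J(E)$ is odd. The claim follows, as $J(E)[p]=0$ and $\dim\Sha(J/E)[p]$ is even.
\end{proof}

From now on $\ell=p$ and $k=E$. The next argument is that of \cite[Appendix A]{MR}.

\begin{Lemma}\label{lem:even}
Let $u\in E^\times$, and if $p$ is odd assume that $u\cdot cu=1$. Then $\Sha(J_u/E)[1-\zeta]$ has even dimension.
\end{Lemma}

\begin{proof}
Only the case of odd $p$ remains.
The action of $G_E$ on $\Z[\zeta]$ through $\zeta^{\chi_u}$ extends to a dihedral action of $G_F$.
So $J_u$ descends to $F$, and $c$ acts on $\Sha(J_u/E)$ with $ca=\bar ac$ for $a\in\Z[\zeta]$.
The form $\mathrm{Tr}(a\bar b/(\zeta-\zeta^{-1})^{p-2})$ on $\Z[\zeta]$ is unimodular, antisymmetric and $\zeta$-invariant,
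and it changes sign under complex conjugation.
Together with the polarization of $J$ it identifies $J_u$ with its dual over $E$.
The Cassels--Tate pairing becomes a perfect symmetric pairing on the finite group $\Sha(J_u/E)$, with
$\langle ax,y\rangle=\langle x,\bar ay\rangle$ and $\langle cx,cy\rangle=-\langle x,y\rangle$.
Then $[x,y]=\langle x,cy\rangle$ is perfect and antisymmetric, and $[ax,y]=[x,ay]$.
As $p$ is odd, a finite $\Z_p[\zeta]$-module with such a pairing has the form $N\oplus N$.
\end{proof}

Fix a nonzero class $t\in\Sel_p(J/F)\subseteq H^1(E,V)$.

\begin{Definition}
A prime $\q$ of $E$ is {\em admissible} if it is split over $F$ and not above $S$,
if $\dim J(E_\q)[p]=1$ and $\loc_\q(t)=0$, and if it has a generator $\pi_\q$ that is a $p$-th power at all places above $S'$.
We fix such a generator, and put $u_\q=\pi_\q$ if $p=2$ and $u_\q=\pi_\q/c\pi_\q$ if $p$ is odd.
\end{Definition}

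For admissible $\q$, the space $H^1(E_\q,V)$ has dimension two, and we identify the line $H^1_\ur$ with $\F_p$.

\begin{Lemma}\label{lem:Chebotarev}
Let $N\subseteq H^1(E,V)$ be a finite subspace containing $t$, and $\varphi$ a linear form on $N$ with $\varphi(t)=0$.
Then there are infinitely many admissible primes $\q$ at which $N$ is unramified and $\loc_\q|_N\in\F_p^\times\varphi$.
\end{Lemma}

\begin{proof}
Let $E_N/E(V)$ be the extension cut out by the classes in $N$.
Since $H^1(\Gamma,V)=0$ and $V$ is absolutely irreducible, $\mathrm{Gal}(E_N/E(V))=\mathrm{Hom}(N,V)$.
So $\mathrm{Gal}(E_N/E)$ has the same abelianization as $\Gamma$, and every nontrivial abelian subextension of $E_N/E$ is ramified at $v_0$.
Hence $E_N$ is linearly disjoint from every ray class field $E'$ of $E$ with modulus supported above $S'$.

Take $\gamma\in\Gamma$ with $\dim V^\gamma=1$.
Changing a lift $g\in\mathrm{Gal}(E_N/E)$ of $\gamma$ by an element of $\mathrm{Hom}(N,V)$,
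we can arrange that evaluation at $g$, a map $N\to V/(\gamma-1)V\cong\F_p$, is $\varphi$.
By Chebotarev's theorem, infinitely many primes of degree one have Frobenius class $g$ and split completely in $E'$.
If the modulus is large enough, almost all of them are as required.
\end{proof}

Let $n$ be a finite set of admissible primes lying above distinct primes of $F$. Whenever we add primes to $n$, we keep this property.
For
\begin{equation}\label{eq:u}
 u=\prod_{\q\in n}u_\q^{a_\q},\qquad p\nmid a_\q,
\end{equation}
let $\Sel(n)\subseteq H^1(E,V)$ be the Selmer group of $1-\zeta$ on $J_u$, which is defined by the local conditions $L_v(u)$.
By Lemma \ref{lem:local}, these differ from the conditions for $\Sel(\emptyset)=\Sel_p(J/E)$ only at the primes dividing $u$,
where they are lines that do not depend on $u$.
So $\Sel(n)$ is independent of the $a_\q$ and contains $t$, and each local condition is its own orthogonal complement.
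For odd $p$, the group $\Sel(n)$ is the sum of its eigenspaces $\Sel(n)^\pm$ under $c$, and $t\in\Sel(n)^+$.

\begin{Lemma}\label{lem:step}
Let $n'=n\cup\{\q\}$ with $\q\notin n$. If $p=2$, let $N=\Sel(n)$ and $N'=\Sel(n')$.
If $p$ is odd, let $N=\Sel(n)^\epsilon$ and $N'=\Sel(n')^\epsilon$ for a sign $\epsilon$.
If $\loc_\q(N)\neq0$, then $N'$ is the kernel of $\loc_\q$ on $N$.
Otherwise $N'=N\oplus\F_ps$, where $s$ is ramified at $\q$.
\end{Lemma}

\begin{proof}
Let $\tilde N$ be defined like $N$, but without the conditions at the primes dividing $u_\q$.
It suffices to show that $\loc_\q(\tilde N)$ is one of the two lines $H^1_\ur$ and $L_\q(u_\q)$.

By Poitou--Tate duality, a self-dual Selmer group that is relaxed at finitely many primes has as its image
in the local cohomology at these primes a subspace equal to its own orthogonal complement.
For $p=2$ it follows that $\loc_\q(\tilde N)$ is a line. If it were neither of the two, then $N=N'$, contrary to \eqref{eq:parity}.
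For odd $p$, the two eigenspaces of $c$ on $H^1(E_\q,V)\oplus H^1(E_{c\q},V)$ are orthogonal,
and each projects isomorphically onto $H^1(E_\q,V)$, preserving the pairing up to a factor $2$.
So $\loc_\q(\tilde N)$ is an isotropic line.
The pairing on $H^1(E_\q,V)$ is symmetric and nondegenerate, so there are only two such lines.
\end{proof}

We have no control over the class of $u_\q$ in $K^\times/(K^\times)^p$. The next lemma uses only that there are finitely many classes.

\begin{Lemma}\label{lem:colours}
Let $K\supseteq E$ with $K^\times/(K^\times)^p$ finite.
Then there are $n$ and $u$ as in \eqref{eq:u} with $\Sel(n)=\F_pt$ and $u\in(K^\times)^p$.
\end{Lemma}

\begin{proof}
Call the class of $u_\q$ in $K^\times/(K^\times)^p$ the {\em colour} of $\q$.

Let $p$ be odd. Discard the finitely many admissible primes whose colour occurs only finitely often,
and start with a set $n$ containing two primes of each remaining colour.
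Let $(a,b)$ be the dimensions of $\Sel(n)^+$ and $\Sel(n)^-$. Then $a\geq1$, and $a+b$ is odd by Lemmas \ref{lem:odd} and \ref{lem:step}.
Adding a prime changes each of $a$ and $b$ by $\pm1$.
By Lemma \ref{lem:Chebotarev} we can choose the two signs freely, as long as $a$ stays at least $1$ and $b$ at least $0$.
Suppose that $a+b\geq3$. If $a\geq2$ and $b\geq1$, we pass to $(a-1,b-1)$.
Otherwise we first pass from $(a,0)$ to $(a-1,1)$, or from $(1,b)$ to $(2,b-1)$.
So we reach $(1,0)$ after finitely many steps.
Every colour that occurs in the resulting set $n$ occurs at least twice.
Since $p$ is odd, we can choose exponents $a_\q$ prime to $p$ whose sum over each colour is divisible by $p$.
Then $u\in(K^\times)^p$.

Let $p=2$, and take all $a_\q=1$. We start with $n=\emptyset$.
Suppose that $u\in(K^\times)^2$ and that $\dim\Sel(n)$ is odd and at least $3$.
We will add two pairs of equally coloured primes so that the dimension drops by $2$. By Lemma \ref{lem:odd} this suffices.

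Choose $m$ with $2^m>|K^\times/(K^\times)^2|$, and a nonzero form $\varphi$ on $\Sel(n)$ with $\varphi(t)=0$. Let $N_0$ be its kernel.
By Lemma \ref{lem:Chebotarev} there are primes $\q_0,\dots,\q_m$ of the same colour that all induce $\varphi$.
By Lemma \ref{lem:step},
$$
 \Sel(n\cup\{\q_0,\q_j\})=N_0\oplus\F_2s_j\qquad(1\leq j\leq m),
$$
where $s_j$ is ramified at $\q_j$ and unramified at $\q_i$ for $i\neq0,j$.
So the sum $N=N_0+\sum_j\F_2s_j$ is direct.
Since $\dim N_0\geq2$, there is a nonzero form on $N_0$ that vanishes at $t$.
It has $2^m$ extensions to $N$, and each of them is induced by an admissible prime.
Two of these primes, $\rr$ and $\rr'$, have the same colour, and their forms differ at some $s_j$.
On $N_0\oplus\F_2s_j$ the two forms are nonzero and distinct, hence independent.
By Lemma \ref{lem:step}, the group $\Sel(n\cup\{\q_0,\q_j,\rr,\rr'\})$ has dimension $\dim\Sel(n)-2$.
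\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kill}]
Lift a given nonzero element to $t\in\Sel_p(J/F)$, and take $n$ and $u$ from Lemma \ref{lem:colours}.
The group $\Sha(J_u/E)[1-\zeta]$ is a quotient of $\Sel(n)=\F_pt$, so it vanishes by Lemma \ref{lem:even}.
Hence $t$ maps to zero in $H^1(E,J_u)$.
If $n=\emptyset$, this says that $t$ is the Kummer class of a point of $J(E)$.
Otherwise let $E'=E(u^{1/p})\subseteq K$. Then $t$ maps to zero in $H^1(E,\mathrm{Res}_{E'/E}J)=H^1(E',J)$.
\end{proof}

\section{Constructing points}

\noindent
If $C$ is a locally soluble smooth projective curve over a number field,
then every rational point of the Picard scheme of $C$ is represented by a divisor.
Indeed, the obstruction is a Brauer class that vanishes at all places. We use this twice.

\begin{proof}[Proof of Theorem \ref{thm:F2}]
Replacing $Y$ by $Y\times\mathbb{P}^2$, we may assume that $\dim Y\geq2$.
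Suppose that a prime $p$ divides the index of $Y$, that is, the degree of every closed point.
Let $L/K$ be a finite Galois extension with $\mu_p\subseteq L$ and $Y(L)\neq\emptyset$.
The fixed field of a Sylow $p$-subgroup contains $\mu_p$, and $L$ is reached from it by a tower of extensions of degree $p$.
Replace $K$ by the last field in this tower over which $p$ divides the index.
The hypotheses are preserved, and $Y$ now has a closed point $Q$ of degree $pm$ with $p\nmid m$.
By Lemma \ref{lem:descend}, $Y$ and $Q$ are defined over a number field $F$ with $\mu_p\subseteq F\subseteq K$ over which $Y$ is locally soluble.

Consider the finitely many characters $F^\times\to\{\pm1\}$ that factor through $K^\times/(K^\times)^2$.
Some of them may be finite products of characters of the groups $F_v^\times/(F_v^\times)^2$.
By weak approximation the factors are then unique.
Let $S_0$ be the finite set of places at which a nontrivial factor occurs.
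Apply Proposition \ref{prop:curve} to get $C$, $J$ and $v_0$, and define $S$ and $S'$ as in Section \ref{sec:twists}.

If $p$ is odd, choose any $d$ satisfying \eqref{eq:d}. If $p=2$, we claim that $d$ can be chosen in $(K^\times)^2$.
Let $U$ be the group of elements of $F^\times$ that are squares at $S'$ and have even valuation at $v_0$.
Let $\varepsilon:U\to\{\pm1\}$ be the character whose kernel consists of the squares at $v_0$.
If the claim fails, then $\varepsilon$ is trivial on $U\cap(K^\times)^2$, so it is induced by a character $\theta$ of $K^\times/(K^\times)^2$.
The restriction of $\theta$ to $F^\times$ kills the elements that are squares at all $v\in S$.
Hence it factors through $\prod_{v\in S}F_v^\times/(F_v^\times)^2$, and its factor at $v_0$ is nontrivial.
This contradicts $v_0\notin S_0$.

In both cases $K'=K(\sqrt d)$ has degree prime to $p$ over $K$, and $K'^\times/(K'^\times)^p$ is finite by $\mathrm{(F2)}$.
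By Proposition \ref{prop:curve}(1), the class of the torsor $\Pic^m_C$ lies in $\Sha(J/F)[p]$.
By Proposition \ref{prop:kill}, this torsor has a point over a number field inside $K'$. So $C$ has a divisor of degree $m$ over $K'$.
Pushing forward gives a zero-cycle of degree $m[K':K]$ on $Y$ over $K$. This degree is prime to $p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $K$ is large, we may replace $X$ by a smooth projective model, and we may assume that $\dim X\geq1$.
By Lemmas \ref{lem:descend} and \ref{lem:pencil}, $X$ contains a smooth projective curve $C$ that is defined and locally soluble over a number field in $K$.
A smooth variety with a point over a completion of a number field has an algebraic such point, so $C(K^v)\neq\emptyset$ for all $v$.

Suppose that $\Pic^1_C$ has no $K$-point. Its class has $p$-power order, so some multiple $T$ of it has order $p$.
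We have $T(K^v)\neq\emptyset$ for all $v$. So the variety $Y$ of Proposition \ref{prop:Y} has a point over every $K^v$, but none over $K$.
The field $K$ satisfies $\mathrm{(F1)}$, and hence $\mathrm{(F2)}$ \cite[\S2]{FehmJahnke}.
Theorem \ref{thm:F2} and Fact \ref{fact:large} now give $Y(K)\neq\emptyset$, a contradiction.
Thus $\Pic^1_C$ has a point over a number field inside $K$.
So $C$ has a divisor of degree one over $K$, and $C(K)\neq\emptyset$ by Fact \ref{fact:large}.
\end{proof}

\section{Procyclic and supersimple fields}

\noindent
Theorem \ref{thm:main} can be applied to one Sylow subgroup at a time:

\begin{Corollary}\label{cor:Sylow}
Assume $\mathrm{(TS)}$. Let $K\subseteq\Qbar$ be such that all Sylow subgroups of $G_K$ are finitely generated,
and let $X$ be a smooth $K$-variety with $X(K^v)\neq\emptyset$ for all $v$.
Then $X$ has a zero-cycle of degree one. If $X$ is a torsor under an abelian variety, then $X(K)\neq\emptyset$.
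\end{Corollary}

\begin{proof}
For each $p$, Theorem \ref{thm:main} gives a point of $X$ over the fixed field of a Sylow $p$-subgroup, and so a closed point of degree prime to $p$.
The class of a torsor is killed by the degree of each of its closed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
By Corollary \ref{cor:Sylow} and Theorem \ref{thm:main}, applied to smooth loci, it suffices to show that $K^v=\Qbar$ for all $v$.
Suppose that $K^v\neq\Qbar$. As $G_K$ is abelian, $K^v/K$ is Galois.
If $v$ is archimedean, then $K^v$ is a real closure of $K$. It has no nontrivial $K$-automorphism, so $K=K^v$ is real closed.
Otherwise, all extensions of $v$ to $K^v$ are conjugate, hence henselian and of rank one.
By F.~K.~Schmidt's theorem \cite[4.4.1]{EP} they coincide.
So $v$ extends uniquely to $\Qbar$, and $K$ is henselian. Both cases are excluded.
\end{proof}

\begin{Corollary}\label{cor:simple}
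Assume $\mathrm{(TS)}$. Every supersimple field $K\subseteq\Qbar$ whose absolute Galois group is pro-$p$ is PAC.
\end{Corollary}

\begin{proof}
By \cite{PP}, $K$ satisfies $\mathrm{(F1)}$, so the pro-$p$ group $G_K$ is finitely generated.
By Theorem \ref{thm:main} it suffices to show that $K^v=\Qbar$ for all $v$.
If not, some monic $h\in K[T]$ of degree at least two has no root in $K^v$. Let
$$
 U=\{a\in K: T+ah(T)\mbox{ has a root in }K^v\}.
$$
Any such root lies in the compositum of the subextensions of $K^v/K$ of degree at most $\deg h$.
This compositum is finite over $K$ by $\mathrm{(F1)}$, so $U$ is definable in $K$.
The set $U$ is $v$-bounded, because $z/h(z)$ is bounded on the completion.
It contains a neighbourhood of $0$, by Hensel's lemma or the intermediate value theorem.
Hence $bU\subsetneq U$ for every sufficiently small $b\in K^\times$.
The sets $b^nU$ then witness the strict order property, which no simple theory has.
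\end{proof}

\end{document}
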